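\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pol}{v^{O(1)}}
\newcommand{\ex}{\exp(v^{O(1)})}

\title{The number of minimal models of a variety of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
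A complex variety of general type has finitely many minimal models, and
their number is known to be bounded by some function of the dimension
and the volume. We show that this function is singly exponential in the
volume. In dimension $n\ge3$, the largest number of minimal models of a
variety of volume at most $v$ lies, for large $v$, between
$\exp(cv^{n-1})$ and $\exp(v^{C})$, where $c,C>0$ depend only on $n$.
\end{abstract}

\section{Introduction}

A surface of general type has exactly one minimal model. From dimension
three on, uniqueness is lost, because a flop turns one minimal model
into another. What survives is finiteness, proved by Kawamata and
Matsuki \cite{KaMa} for threefolds and by Birkar, Cascini, Hacon and
McKernan \cite{BCHM} in general.

Cascini and Lazi\'c \cite{CL} conjectured that the topology of a smooth
threefold of general type bounds its number of minimal models.
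Martinelli, Schreieder and Tasin \cite{MST} confirmed this by showing
that, in any dimension, the number is bounded in terms of the volume.
Their proof stratifies a bounded family and yields no estimate. There
are explicit results for threefolds of Picard number three
\cite{Mar}, but we know of no estimate in terms of the volume, even in
dimension three.

Let $\mu_n(v)$ be the largest number of marked minimal models of an
$n$-dimensional variety of general type and volume at most $v$. How
fast does $\mu_n(v)$ grow?

We prove that the growth is singly exponential. For each $n\ge3$,
Theorems \ref{th:upper} and \ref{th:lower} give constants $c,C>0$ with
\[
 \exp(c\,v^{n-1})\le\mu_n(v)\le\exp(v^{C})
\]
for all large $v$. Thus $\log\log\mu_n(v)$ has the exact order
$\log v$. The same bounds hold when minimal models are counted up to
abstract isomorphism. We also show that the Picard number of a minimal
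model is polynomially bounded in the volume, and Corollary
\ref{cor:betti} gives a singly exponential bound in the conjecture of
Cascini and Lazi\'c. We do not determine the best exponent $C$.

The minimal models correspond to chambers in a space of divisors. We
show that the dimension of this space, and the number of digits in the
equation of each wall, are polynomial in $v$. This requires polynomial
bounds for the singularities and the topology of the canonical model.
They rest on an inequality for pluricanonical forms (Proposition
\ref{prop:main}), which we obtain from a tower of discriminants. Such
towers go back to Jung, and our compactification of the tower is
modeled on the weak resolutions of \cite{AdJ,BP}. From Han, Qi and
Zhuang \cite{HQZ} we take the idea of controlling Cartier indices on
all models at once by local volumes.

Section \ref{sec:notions} fixes notation. Section \ref{sec:sing} bounds
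the number of crepant divisors, log canonical thresholds and local
Cartier indices. Section \ref{sec:top} deduces that the canonical model
has a triangulation of polynomial size, and Section \ref{sec:weil} uses
it to find generators for the Weil divisors modulo the $\Q$-Cartier
ones. The upper bound is proved in Section \ref{sec:upper} and the
lower bound in Section \ref{sec:lower}.

\section{Notions and notation}\label{sec:notions}

We work over $\C$ with the terminology of \cite{KM98}. Throughout,
$n\ge3$ and $v\ge2$. Constants implied by $O(\cdot)$ depend only on
$n$.

\subsection{Weights of pluricanonical forms}

Let $F$ be a function field of transcendence degree $n$. A
\emph{divisor of $F$} is a prime divisor $E$ on a normal model of $F$,
identified with its valuation $\ord_E$. As in \cite{MN}, the
\emph{weight} of a nonzero rational $m$-canonical form $\sigma$ is
\[
 \wt_E(\sigma)=1+\ord_E(\sigma)/m .
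\]
If $E'$ is a divisor of a finite extension of $F$, lying over $E$ with
ramification index $e$, then the Hurwitz formula gives
\begin{equation}\label{eq:hurwitz}
 \wt_{E'}(\sigma)=e\,\wt_E(\sigma).
\end{equation}

\begin{lemma}\label{lem:log}
Let $u_1,\dots,u_n\in F$ be algebraically independent and
$\eta=\bigwedge_i du_i/u_i$. Then $\wt_E(\eta)$ is a nonnegative
integer. It is zero if and only if $E$ is \emph{monomial} in $u$, that
is, the order of every polynomial in the $u_i$ is the least order of
its terms.
\end{lemma}

\begin{proof}
If all $u_i$ have order zero, then $\wt_E(\eta)\ge1$. Also $E$ is not
monomial, because $\ord_E$ is nontrivial on $\C(u)$. Otherwise, after
an invertible monomial substitution, only $u_1$ has nonzero order.
Then $\eta$ has at most a simple pole, with residue
$\ord_E(u_1)\bigwedge_{i\ge2}d\bar u_i/\bar u_i$. This is nonzero
exactly when the residues $\bar u_2,\dots,\bar u_n$ are algebraically
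independent, which means that $E$ is monomial.
\end{proof}

\subsection{Canonical and minimal models}

Until the end of Section \ref{sec:upper}, $X$ is the canonical model of
an $n$-dimensional variety of general type and volume at most $v$. Thus
$X$ has canonical singularities, $K_X$ is ample and $K_X^n\le v$. We
put $F=\C(X)$ and write $A(E)\ge1$ for the log discrepancy of a divisor
$E$ of $F$ with respect to $X$.

A \emph{form of degree $m$} is a nonzero element
$\sigma\in H^0(X,mK_X)$. Its divisor $\dv\sigma$ on $X$ is
$\Q$-Cartier, and its \emph{zeros} are the points of the support of
$\dv\sigma$. We have
\begin{equation}\label{eq:A}
 \wt_E(\sigma)=A(E)+\ord_E(\dv\sigma)/m,
 \qquad A(E)=\min_\sigma\wt_E(\sigma),
\end{equation}
where the minimum is over the forms of all degrees.

A \emph{marked minimal model} is a projective $\Q$-factorial terminal
variety $Y$ with $K_Y$ nef, together with an identification $\C(Y)=F$.
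The induced map $\pi\colon Y\to X$ is a morphism with $K_Y=\pi^*K_X$.
Its exceptional divisors are the \emph{crepant divisors}, namely the
divisors $E$ that are exceptional over $X$ and have $A(E)=1$. In
particular, all marked minimal models are isomorphic in codimension
one.

\subsection{A projection}

\begin{fact}[Hacon--McKernan, Takayama, Tsuji \cite{HM,Tak,Tsu}]
There is an integer $m_0$, depending only on $n$, such that $|m_0K_X|$
defines a birational map. In particular, $K_X^n\ge m_0^{-n}$.
\end{fact}

The image of this map has degree $d\le m_0^nv$. Let $\bar X$ be its
normalization, and take general forms $s_0,\dots,s_{n+1}$ of degree
$m_0$. Then $(s_0:\dots:s_n)$ is a finite morphism $\bar X\to\Pp^n$ of
degree $d$. Put $x_i=s_i/s_0$ for $1\le i\le n$ and $z=s_{n+1}/s_0$.
Then $F=\C(x,z)$ and $Q(x,z)=0$, where $Q$ is irreducible of total
degree $d$ and monic of degree $d$ in $z$. Let $\Delta\in\C[x]$ be the
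discriminant of $Q$, let $L$ be the pullback of the hyperplane at
infinity, and write $dx=dx_1\wedge\dots\wedge dx_n$.

\begin{lemma}\label{lem:forms}
Every form of degree $m$ equals $g\,\Delta^{-m}(dx)^m$ for some
$g\in F$ that is integral over $\C[x]$. The norm $\Nm(g)\in\C[x]$ has
degree at most $md^3$, and $g\,\partial_zQ$ is a polynomial in $x,z$
of degree at most $md^2+d$.
\end{lemma}

\begin{proof}
By \eqref{eq:A}, the form is regular along every prime divisor $D$ of
$\bar X$. If $D$ lies over $\A^n$ with ramification index $e$, then
$\ord_D(dx)=e-1\le\ord_D(\Delta)$. If $D$ lies at infinity, then
$\ord_D(dx)<0$. Since $\deg\Delta\le d^2$, it follows that
$g\in H^0(\bar X,md^2L)$. This gives the integrality and the bound on
the norm. Write $Q(x,T)/(T-z)=\sum_ib_iT^i$, where $b_i$ has degree at
most $d-1-i$ in $x,z$. Lagrange interpolation yields
$g\,\partial_zQ=\sum_i\operatorname{Tr}(gb_i)z^i$, and the $i$th trace
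is a polynomial of degree at most $md^2+d-1-i$.
\end{proof}

A divisor of a finite extension of $F$ is called \emph{affine} if all
$x_i$ have nonnegative order along it. Every divisor becomes affine
after $s_0$ is exchanged with a suitable $s_j$, $0\le j\le n$. Our
bounds hold equally for these $n+1$ choices, so it will suffice to
treat affine divisors.

\section{The singularities of the canonical model}\label{sec:sing}

\subsection{A tower of discriminants}

Let $g_0$ correspond to $s_0$ in Lemma \ref{lem:forms}, and set
$B_n=\Delta\cdot\Nm(g_0)$. Over $\{B_n\ne0\}$, the map $\bar X\to\Pp^n$
is \'etale and $s_0$ is a nowhere vanishing $m_0$-canonical form on
$\bar X$.

We define polynomials $P_n,\dots,P_1$ in this order. Suppose that a
nonzero $B_i\in\C[x_1,\dots,x_i]$ is given. If it is constant, we
replace it by $x_i$. After a general linear change of $x_1,\dots,x_i$,
its degree in $x_i$ equals its total degree. Let $P_i$ be the
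squarefree part of the product of all nonconstant derivatives
$\partial^kB_i/\partial x_i^k$ with $k\ge0$, scaled to be monic in
$x_i$. Let $B_{i-1}$ be the discriminant of $P_i$ with respect to
$x_i$. Later changes of coordinates do not affect these properties.

The polynomial $P=P_1\cdots P_n$ has degree $\pol$, and $B_i$ divides a
power of $P_i$. Let $Z_i$ be the set of roots of $P_i$, as a polynomial
in $x_i$, in an algebraic closure of $F$. These roots are integral over
$\C[x_1,\dots,x_{i-1}]$. Let $\tilde F=F(Z_1,\dots,Z_n)$, and let
$\mathcal U\subset\tilde F^*$ be the group generated by all
$x_i-\alpha$ with $\alpha\in Z_i$. Note that $P\in\mathcal U$.

For $c\in Z_1\times\dots\times Z_n$ we write
\[
 y_i=x_i-c_i,\qquad
 \eta_c=\bigwedge_{i}\frac{dy_i}{y_i}=\frac{dx}{y_1\cdots y_n}.
\]
By induction on $i$, both $c_i$ and $x_i$ are integral over
$\C[y_1,\dots,y_i]$, and
\begin{equation}\label{eq:degree}
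 [F(c):\C(y)]\le d\prod_i\deg P_i=\pol .
\end{equation}
We say that $c$ is \emph{adapted} to an affine divisor $E$ of
$\tilde F$ if $\ord_E(y_i)\ge\ord_E(x_i-\alpha)$ for all $i$ and all
$\alpha\in Z_i$.

\begin{lemma}\label{lem:derivative}
If $c$ is adapted to $E$, then
$\ord_E\bigl(\frac{y_i}{u}\frac{\partial u}{\partial y_i}\bigr)\ge0$
for all $u\in\mathcal U$ and all $i$.
\end{lemma}

\begin{proof}
By completion, we embed $\tilde F$ in $\kappa((\tau))$, where
$\kappa\supset\C$ is algebraically closed and $\ord_\tau$ restricts to
$\ord_E$. Fix $i$. The substitution $y_i\mapsto y_i(1+t)$, with the
other $y_k$ fixed, extends by Hensel's lemma to a homomorphism
\[
 \Phi\colon\tilde F\to\tilde F[[t]]\subset\kappa((\tau))[[t]],\qquad
 \Phi(u)=u+t\,y_i\,\partial u/\partial y_i+\cdots .
\]
Let $\mathcal O=\bigcup_e\kappa[[\tau^{1/e},t]]$. We call an element
of $\mathcal O$ a \emph{pseudo-unit} if it is a power of $\tau$ times a
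unit. Products and divisors of pseudo-units are pseudo-units.

We show by induction on $k$ that $\Phi(x_k)\in\mathcal O$ and that
$\Phi(x_k-\alpha)$ is a pseudo-unit for all $\alpha\in Z_k$. The
$\Phi(\alpha)$ are the roots of a monic polynomial over $\mathcal O$.
Its discriminant is a nonzero constant if $k=1$, and divides a power of
$\Phi(P_{k-1})$ otherwise. So it is a pseudo-unit. By the
Abhyankar--Jung theorem \cite{PR}, such a polynomial splits over
$\mathcal O$. Hence the $\Phi(\alpha)$ lie in $\mathcal O$, and their
pairwise differences are pseudo-units.

Now $\Phi(y_k)$ is a pseudo-unit, so
$\Phi(x_k)=\Phi(c_k)+\Phi(y_k)\in\mathcal O$. For $\alpha\ne c_k$,
\[
 \Phi(x_k-\alpha)=\Phi(y_k)+\Phi(c_k-\alpha)
\]
is a sum of two pseudo-units. It can fail to be a pseudo-unit only if
their exponents agree and their leading coefficients cancel. Setting
$t=0$ would then give $\ord_E(x_k-\alpha)>\ord_E(y_k)$, which is
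excluded. This completes the induction.

For $u\in\mathcal U$, it follows that $\Phi(u)$ is a unit of
$\mathcal O$ times a possibly negative power of $\tau$. Hence
$\Phi(u)/u\in\mathcal O$, and we take the coefficient of $t$.
\end{proof}

The derivatives were included in $P_i$ for the sake of the next lemma,
a device due to Cohen \cite{Coh}.

\begin{lemma}\label{lem:cohen}
For every affine divisor $E$ of $F$, there are a divisor $\tilde E$ of
$\tilde F$ over $E$ and a tuple $c$ adapted to $\tilde E$ such that the
restriction of $\tilde E$ to $F(c)$ is unramified over $E$.
\end{lemma}

\begin{proof}
Embed $F$ in $K=\kappa((\tau))$ as above, with $\tau$ a uniformizer of
$E$. An extension $\tilde F\to\bar K$ of this embedding defines
$\tilde E$. The disc
\[
 \{\xi\in\bar K:\ \ord(\xi-x_i)\ge\max_{\alpha\in Z_i}\ord(x_i-\alpha)\}
\]
is stable under $\operatorname{Gal}(\bar K/K)$ and meets $Z_i$. If a
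polynomial has $k\ge1$ roots in this disc, counted with multiplicity,
then its derivative has $k-1$. To see this, rescale to the unit disc
and reduce to the residue field, which has characteristic zero. So the
highest derivative of $B_i$ with a root in the disc has exactly one
root $c_i$ there. This root lies in $K$. Hence $c$ is adapted and
$F(c)\subset K$.
\end{proof}

\subsection{A lower bound on weights}

\begin{proposition}\label{prop:main}
There is a positive integer $M=\pol$ with the following property. If
$c$ is adapted to an affine divisor $E$ of $\tilde F$, then every form
$\sigma$ on $X$ satisfies
\[
 \wt_E(\sigma)\ge\wt_E(\eta_c)+\ord_E(P)/M .
\]
\end{proposition}

\begin{proof}
Consider
\[
 \Psi(T)=\prod_{i}\ \prod_{\alpha,\alpha'\in Z_i}
 \bigl((x_i-\alpha)-T(x_i-\alpha')\bigr).
\]
It has degree $\delta=\sum_i(\deg P_i)^2$ in $T$, and its coefficients
are polynomials in $x$ of degree at most $\delta$. They define a
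rational map $\Pp^n\dashrightarrow\Pp^\delta$. Let $W$ and $\tilde W$
be the normalizations of the closure of its graph in $F$ and
$\tilde F$. The map $(\Pp^1)^\delta\to\Pp^\delta$ from roots to
coefficients is finite. Therefore each ratio
$(x_i-\alpha)/(x_i-\alpha')$ is a morphism $\tilde W\to\Pp^1$, and
these ratios together with $x$ give a finite morphism
$\tilde W\to\Pp^n\times(\Pp^1)^\delta$.

The pullback $H_W$ of $\mathcal O(1,1)$ is ample on $W$, the pullback
of $L$ is nef, and $(1+\delta)L-H_W$ is effective. Hence every affine
prime divisor $D_0$ on $W$ satisfies
\begin{equation}\label{eq:M}
 \ord_{D_0}(P)\le\deg P\cdot(L\cdot H_W^{n-1})
 \le\deg P\cdot d\,(1+\delta)^{n-1}=:M .
\end{equation}

Let $p$ be the center of $E$ on $\tilde W$. The ratios
$y_i/(x_i-\alpha)$ are morphisms to $\Pp^1$ and have nonnegative order
along $E$, so they are regular at $p$. Thus $c$ is adapted to every
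prime divisor $D\subset\tilde W$ through $p$. Let $m$ be the degree of
$\sigma$ and $h=\sigma/\eta_c^m$. We claim that for all such $D$,
\begin{equation}\label{eq:claim}
 M\ord_D(h)\ge m\ord_D(P).
\end{equation}

Suppose first that $\ord_D(P)=0$. Over $\{P\ne0\}\subset\A^n$, the map
$\tilde W\to\Pp^n$ is finite and \'etale, and the $y_i$ are units. So
$\eta_c$ has order zero along $D$. Since $\sigma$ is regular along $D$,
\eqref{eq:claim} holds.

Now suppose that $\ord_D(P)>0$. The function field of $D$ is algebraic
over the field generated by the residues of the $x_i$ and of the
ratios of order zero. As the $x_i$ are integral over $\C[y]$, we may
replace them here by the $y_i$. So there are
$u_2,\dots,u_n\in\mathcal U$ of order zero with algebraically
independent residues. With $u_1=P$, Lemma \ref{lem:log} shows that
\[
 \bigwedge_j\frac{du_j}{u_j}
 =\det\Bigl(\frac{y_i}{u_j}\frac{\partial u_j}{\partial y_i}\Bigr)\,\eta_c
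\]
has weight zero along $D$. The determinant is regular along $D$ by
Lemma \ref{lem:derivative}, so $\wt_D(\eta_c)=0$. Let $e$ be the
ramification index of $D$ over its image $D_0\subset W$. By
\eqref{eq:hurwitz} and \eqref{eq:A} we have
$\ord_D(h)=m\wt_D(\sigma)\ge me$, while $\ord_D(P)\le eM$ by
\eqref{eq:M}. This proves \eqref{eq:claim}.

Since $\tilde W$ is normal, $h^M/P^m$ is regular at $p$. Its order
along $E$ is therefore nonnegative, which is the assertion.
\end{proof}

\subsection{An upper bound on the number of crepant divisors}

\begin{theorem}\label{th:crepant}
There are at most $\pol$ crepant divisors over $X$.
\end{theorem}

\begin{proof}
Let $E$ be an affine crepant divisor. We first show that
$\ord_E(P)>0$. Otherwise, $\bar X$ is smooth at the center of $E$, all
forms are regular there, and $s_0$ does not vanish there. So the
minimum in \eqref{eq:A} is attained by $s_0$ and equals the log
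discrepancy of $E$ on $\bar X$. As this minimum is $1$, $E$ is a
divisor on $\bar X$. Moreover, by \eqref{eq:A} the center of $E$ on
$X$ is not contained in $\dv s_0$. So the $x_i$ are regular at that
center, and their residues generate a field of transcendence degree
$n-1$. Thus $E$ is a divisor on $X$, a contradiction.

Take $\tilde E$ and $c$ from Lemma \ref{lem:cohen}, and let $E'$ be
the restriction of $\tilde E$ to $F(c)$. Proposition \ref{prop:main},
\eqref{eq:hurwitz} and \eqref{eq:A} give
\[
 1=A(E)\ge\wt_{E'}(\eta_c)+\ord_{E'}(P)/M .
\]
By Lemma \ref{lem:log}, $\wt_{E'}(\eta_c)=0$ and $E'$ is monomial in
$y$. Furthermore, $0\le\ord_{E'}(y_i)\le\ord_{E'}(P)\le M$. There are
$\pol$ choices for $c$, and then at most $(M+1)^n$ choices for the
restriction of $\ord_{E'}$ to $\C(y)$. By \eqref{eq:degree}, each of
these has $\pol$ extensions to $F(c)$.
\end{proof}

\subsection{From log canonical thresholds to Cartier indices}

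\begin{proposition}\label{prop:alpha}
There is an integer $M_1=\pol$ such that $\ord_E(D)\le M_1A(E)$ for
every effective $\Q$-divisor $D\sim_\Q K_X$ and every divisor $E$ of
$F$.
\end{proposition}

\begin{proof}
We may assume that $E$ is affine. Along an extension of $E$ to
$\tilde F$, with $c$ adapted, we have
\[
 \wt(dx)=\wt(\eta_c)+\textstyle\sum_i\ord(y_i)\le\wt(\eta_c)+\ord(P).
\]
So Proposition \ref{prop:main} implies $\wt_E(dx)\le MA(E)$. Write
$D=(\dv\sigma)/m$ with $\sigma=g\,\Delta^{-m}(dx)^m$. A polynomial of
degree $k$ has log canonical threshold at least $1/k$ on $\A^n$. Hence
Lemma \ref{lem:forms} gives
$\ord_E(g)\le\ord_E(\Nm g)\le md^3\wt_E(dx)$, and
\[
 \ord_E(D)\le\wt_E(\sigma)\le\wt_E(dx)+\ord_E(g)/m
 \le(1+d^3)MA(E).\qedhere
\]
\end{proof}

The \emph{local volume} of a klt variety at a closed point is the
infimum of $A(w)^n\operatorname{vol}(w)$ over the valuations $w$ of
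finite log discrepancy centered at that point. Here
$\operatorname{vol}(w)$ is the limit of $n!/k^n$ times the colength of
the ideal $\{w\ge k\}$.

\begin{fact}[{Xu--Zhuang \cite[Corollary 1.4]{XZ}}]\label{fact:XZ}
At a klt point of local volume $V$, every Weil divisor that is
$\Q$-Cartier near the point has Cartier index at most $n^n/V$.
\end{fact}

The following deduction is as in \cite{HQZ}.

\begin{corollary}\label{cor:index}
Let $R=(nm_0M_1)^n=\pol$, and let $Y$ be $X$ or one of its minimal
models. A Weil divisor that is $\Q$-Cartier near a point of $Y$ has
Cartier index at most $R$ at that point.
\end{corollary}

\begin{proof}
Let $w$ be a valuation of finite log discrepancy centered at a closed
point of $Y$. If $\lambda^n\operatorname{vol}(w)<K_Y^n$, then a
dimension count gives an effective $D\sim_\Q K_Y$ with
$w(D)\ge\lambda$. The pair $(Y,D/M_1)$ is log canonical by Proposition
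\ref{prop:alpha}, so $\lambda\le M_1A(w)$. Hence the local volume is at
least $K_X^n/M_1^n\ge(m_0M_1)^{-n}$, and Fact \ref{fact:XZ} applies.
\end{proof}

From now on, we put $r=R!=\ex$.

\section{The topology of the canonical model}\label{sec:top}

Corollary \ref{cor:index} only gives an exponential bound for the
global index of $K_X$. To keep our estimates polynomial, we use forms
of several degrees together.

\subsection{Forms without common zeros}

Let $\Bs_k\subset X$ be the set of common zeros of all forms of degree
at most $k$. We follow Koll\'ar's proof of effective base point
freeness \cite{Kol}, with the Hilbert polynomial replaced by a
quasi-polynomial satisfying a short recurrence. Recurrences of this
kind are used for surfaces in \cite{Bie}.

\begin{proposition}\label{prop:free}
There is an integer $k_0\ge m_0$ with $k_0=\pol$ and
$\Bs_{k_0}=\varnothing$.
\end{proposition}

\begin{proof}
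Let $k\ge m_0$ and let $Z$ be an irreducible component of $\Bs_k$. We
find a form of degree at most $3nkR^3$ that does not vanish identically
on $Z$. By induction on the dimension of $\Bs_k$, we may then take
$k_0=m_0(3nR^3)^n$.

Let $\ell=k!\,r$, and let $\mathfrak M\subset|\ell K_X|$ be spanned by
the powers $\sigma^{\ell/j}$ of the forms $\sigma$ of degree $j\le k$.
Its base locus is $\Bs_k$. Choose a log resolution $f\colon V\to X$ of
$\mathfrak M$, and a simple normal crossing divisor $\sum E_i$
containing the exceptional locus and the fixed part. Write
$K_V=f^*K_X+\sum a_iE_i$, and let $\ell\sum b_iE_i$ be the fixed part
of $f^*\mathfrak M$. We may choose $f$ and general small rational
numbers $\xi_i>0$ so that $f^*K_X-\sum\xi_iE_i$ is ample. Put
\[
 \theta_i=\lambda b_i+\xi_i-a_i,
\]
where $\lambda>0$ is minimal such that $\theta_i=1$ for some $i$ with
$f(E_i)\supset Z$. Since the $\xi_i$ are general, this index is unique,
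and we call it $0$. We have $b_0>0$, so $f(E_0)=Z$.

Let $p\le R$ be the Cartier index of $K_X$ at the generic point of $Z$,
and let $\mathfrak m$ be the maximal ideal there. For each form
$\sigma$ of degree at most $k$, a local equation of $p\dv\sigma$ lies
in $\mathfrak m$. The log canonical threshold of $\mathfrak m$ is at
most $n$. So that of $\mathfrak M/\ell$ at this point is at most
$nkR$, and $\lambda\le nkR$.

For $j\in p\Z$, consider the divisor
\[
 L_j=jK_V-\sum_i\lfloor ja_i+\theta_i\rfloor E_i+E_0
    =K_V+E_0+\lceil N_j\rceil,
\]
where $N_j=(j-1)f^*K_X-\sum(\lambda b_i+\xi_i)E_i$. The coefficient of
$E_0$ in $N_j$ is an integer, and $N_j$ is ample for $j\ge\lambda+2$.
For such $j$, Kawamata--Viehweg vanishing shows that all sections of
$L_j|_{E_0}$ extend to $V$, and that they form a space of dimension
$\chi(j)=\chi(E_0,L_j|_{E_0})$. Since $f_*L_j\le jK_X$, a nonzero
section of $L_j$ is a form $\sigma$ of degree $j$ on $X$. If the
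section does not vanish on $E_0$, then $\ord_{E_0}(\sigma)=ja_0$, and
by \eqref{eq:A} the form does not vanish identically on $Z$. So we need
a small $j\ge\lambda+2$ with $\chi(j)\ne0$.

For $j$ divisible by $r$ we have $L_j=jf^*K_X+G$, with
$G=E_0-\sum\lfloor\theta_i\rfloor E_i$. The divisor $G$ does not
contain $E_0$ and is effective over the generic point of $Z$. Hence
$f_*\mathcal O_{E_0}(G)\ne0$. As $K_X$ is ample, $\chi(j)>0$ for all
large $j$ divisible by $r$.

In general, with braces denoting fractional parts,
\[
 L_j=jf^*K_X+E_0-\sum\theta_iE_i+\sum\{ja_i+\theta_i\}E_i .
\]
By Riemann--Roch, $\chi(j)$ is a linear combination of terms
$j^e\prod_{i\in I}\{ja_i+\theta_i\}$ with $e<n$, where $I$ is a
multiset such that the $E_i$, $i\in I$, have a common point. If
$q\le R$ is the Cartier index of $K_X$ at the image of this point, then
$qa_i\in\Z$ for all $i\in I$. So each product is periodic in $j$ with
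period at most $R$.

It follows that the sequence $s\mapsto\chi(ps)$ satisfies the linear
recurrence with characteristic polynomial $\prod_{q\le R}(T^q-1)^n$,
whose degree is at most $nR^2$. The sequence is not eventually zero, so
it does not have $nR^2$ consecutive zeros. We obtain a suitable $j$
with $j\le\lambda+2+R(nR^2+1)\le3nkR^3$.
\end{proof}

\subsection{A triangulation of polynomial size}

We use quantifier elimination and semialgebraic triangulation in the
following form.

\begin{fact}[{\cite[Chapters 5, 11 and 14]{BPR}}]\label{fact:tri}
Let a compact semialgebraic set and a closed subset be defined by
first-order formulas with a bounded number of real variables and of
polynomials, the latter of degree at most $\delta\ge2$. Then the pair
has a semialgebraic triangulation whose number of simplices is
polynomial in $\delta$, uniformly in the coefficients.
\end{fact}

\begin{theorem}\label{th:tri}
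The variety $X$ has a semialgebraic triangulation with $\pol$ simplices
in which the support of $\dv s_0$ is a subcomplex.
\end{theorem}

\begin{proof}
Let $\sigma_0=s_0,\sigma_1,\dots$ run through bases of the spaces
$H^0(X,jK_X)$ with $1\le j\le k_0$, and let $j_a$ be the degree of
$\sigma_a$. By Proposition \ref{prop:free}, these forms define a finite
morphism from $X$ onto a subvariety $X'$ of a weighted projective
space with coordinates $\zeta_a$. It is birational because
$k_0\ge m_0$.

Let $\Omega$ be the intersection of the affine cone over $X'$ with the
unit sphere, so that $X'=\Omega/S^1$. The invariant monomials in the
$\zeta_a$ and $\bar\zeta_a$ separate the $S^1$-orbits. Those of degree
at most $2k_0$ suffice. Indeed, the factors of an invariant monomial
can be ordered so that all partial sums of their weights lie in
$(-k_0,k_0]$, and so a monomial of higher degree splits into two
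invariant ones. Thus a polynomial map of degree at most $2k_0$ embeds
$\Omega/S^1$ in a Euclidean space. The image is semialgebraic of
dimension $2n$, so a general linear projection to $\R^{4n+1}$ is
injective on it. We add the coordinate $|\zeta_0|^2$ and obtain an
embedding $X'\subset\R^{4n+2}$.

By Lemma \ref{lem:forms},
$\sigma_a=G_a(x,z)\,\bigl(dx/(\Delta\,\partial_zQ)\bigr)^{j_a}$ with a
polynomial $G_a$ of degree $\pol$. The points
$(\lambda^{j_a}G_a(x,z))_a$ of norm one, with $\lambda\in\C$ and
$Q(x,z)=0$, form a dense subset of $\Omega$. So $X'\subset\R^{4n+2}$ is
the closure of the image of a real algebraic subset of $\C^{n+2}$ under
a polynomial map, and all degrees involved are $\pol$. Fact
\ref{fact:tri} gives a triangulation of $(X',\{\zeta_0=0\})$ with
$\pol$ simplices.

Finally, $X$ is the normalization of $X'$. It is therefore homeomorphic
over $X'$ to the normalization of the triangulated pseudomanifold $X'$
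\cite[\S4]{GM80}. The latter maps simplicially to $X'$ and has the same
number of top-dimensional simplices.
\end{proof}

\section{The Weil divisors on the canonical model}\label{sec:weil}

The divisor $rK_X$ is ample and Cartier. By \cite[Theorem 1.1 and Lemma
1.2]{Kol}, its product with an integer depending only on $n$ is very
ample. We denote this product by $H=hK_X$, so that $h=\ex$. Let
\[
 X=X_n\supset X_{n-1}\supset\dots\supset X_2=S
\]
be successive sections by general members of $|H|$. The surface $S$ has
Du Val singularities. Outside a closed subset of codimension three,
$X$ has quotient singularities \cite[Proposition 9.3]{GKKP}. There, and
in particular near $S$, it is a rational homology manifold and all Weil
divisors are $\Q$-Cartier.

\subsection{Generators with small intersection numbers}

Homology and cohomology have rational coefficients unless stated
otherwise. The restriction map
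\begin{equation}\label{eq:lefschetz}
 H_{2n-2}(X)=H^2(X_\reg)\longrightarrow H^2(S_\reg)=H^2(S)
\end{equation}
is injective by the Lefschetz theorem for smooth quasi-projective
varieties \cite[Part II, \S1.2]{GM88}. We denote by
$\gamma\cdot\gamma'$ the intersection number on $S$ of the restrictions
of two classes, or of two Weil divisors.

The Hodge theory in the next lemma is close to \cite[\S3.2]{MST} and
\cite{PP}. Let $\iota\colon H^2(X)\to H_{2n-2}(X)$ be the cap product
with the fundamental class, and let $\Lambda$ be the orthogonal
complement of its image.

\begin{lemma}\label{lem:hodge}
The map $\iota$ is injective. Every element of $\Lambda$ represented by
an integral cycle is the class of a Weil divisor. If the classes of
$D_1,\dots,D_s$ span $\Lambda$, then every Weil divisor is a
$\Q$-linear combination of the $D_i$ and a Cartier divisor.
\end{lemma}

\begin{proof}
Let $f\colon V\to X$ be a log resolution that is an isomorphism over
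$X_\reg$. Since $X$ has rational singularities, the following hold
(see \cite[\S12.1]{KM92} and \cite[\S3.2]{MST}):
\begin{enumerate}
\item[(i)] $f^*\colon H^2(X)\to H^2(V)$ is injective, with cokernel of
Hodge type $(1,1)$;
\item[(ii)] a $\Q$-divisor on $V$ that is numerically trivial over $X$
has a $\Q$-Cartier pushforward.
\end{enumerate}
The kernel of $H^2(V)\to H^2(X_\reg)$ is spanned by exceptional
divisors. So the negativity lemma and (i) show that $\iota$ is
injective, and (ii) shows that a $\Q$-divisor whose class lies in
$\operatorname{im}\iota$ is $\Q$-Cartier.

By \eqref{eq:lefschetz}, $H^2(X_\reg)$ is pure of weight two. It is
therefore a quotient of $H^2(V)$. The image of $\iota$ is a Hodge
substructure of $H^2(S)$ containing an ample class, so the intersection
form is nondegenerate on it. Hence
$H_{2n-2}(X)=\operatorname{im}\iota\oplus\Lambda$ as Hodge structures,
which proves the last assertion. By (i), $\Lambda$ has type $(1,1)$.
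Its elements lift to Hodge classes on $V$ by semisimplicity, and so are
classes of $\Q$-divisors.

Let $\gamma\in H^2(X_\reg,\Z)$ represent an element of $\Lambda$. Then
$k\gamma=c_1(\mathcal L)$ for some $k>0$ and some algebraic line bundle
$\mathcal L$ on $X_\reg$. By the Kummer sequence,
$\operatorname{Pic}(X_\reg)/k$ injects into $H^2(X_\reg,\Z/k)$. So
$\mathcal L$ has a $k$th root, and its rational class is that of
$\gamma$.
\end{proof}

\begin{proposition}\label{prop:gens}
There are $s=\pol$ Weil divisors $D_1,\dots,D_s$ whose classes span
$\Lambda$ and which satisfy $|D_i\cdot D_i|,\ |D_i\cdot H|\le\ex$.
\end{proposition}

\begin{proof}
Call a rational array \emph{small} if it has $\pol$ entries, with
numerators and denominators at most $\ex$. A product of a bounded number
of small matrices is small. By Cramer's rule, the kernel of a small
matrix has a small basis, and a solvable small linear system has a
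small solution.

We use the triangulation of Theorem \ref{th:tri} and its second
barycentric subdivision. The boundary maps, the subdivision maps, and
the cup and cap products are given by small arrays. Hence all homology
and cohomology groups below have bases of small cycles or cocycles,
and the natural maps and products are small in these bases.

Let $\Sigma$ be the $(2n-6)$-skeleton. Local homology is constant along
open simplices, so $X\setminus\Sigma$ is a rational homology manifold.
Let $X^\circ$ be the complement of an open regular neighborhood of
$\Sigma$, taken in the second barycentric subdivision. By duality,
excision and the bound on $\dim\Sigma$, the maps
\[
 H^k(X^\circ)\longrightarrow H_{2n-k}(X^\circ,\partial X^\circ)
 \longleftarrow H_{2n-k}(X)
\]
are isomorphisms for $k=2,4$. Through them, the cup product on
$X^\circ$ gives a small bilinear map
$H_{2n-2}(X)\times H_{2n-2}(X)\to H_{2n-4}(X)$. Evaluating
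$c_1(H)^{n-2}$ on the result gives our intersection form.

The multiplicities of $\dv s_0$ are at most $m_0M_1$ by Proposition
\ref{prop:alpha}, so this divisor is a small simplicial cycle. The class
$c_1(H)$ is the unique solution $\alpha$ of
$\iota(\alpha)=(h/m_0)[\dv s_0]$, and hence it is small. Therefore the
Gram matrix of the intersection form is small, and $\Lambda$ has a
basis of small cycles. We clear denominators and apply Lemma
\ref{lem:hodge}.
\end{proof}

\subsection{From intersection numbers to effective divisors}

\begin{proposition}\label{prop:eff}
Let $D$ be a Weil divisor on $X$ that is Cartier near $S$ and satisfies
$|D\cdot D|,\ |D\cdot H|\le\ex$. Then $|D+tH|\ne\varnothing$ for some
positive integer $t\le\ex$.
\end{proposition}

\begin{proof}
Let $C\subset S$ be an irreducible curve and $e=H\cdot C$. Since
$nH-K_S$ is ample, adjunction on the minimal resolution gives
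$C^2\ge-2-ne$. So the component of $C$ orthogonal to $H$ has square at
least $-(n+3)e^2$. By the Hodge index theorem and the Cauchy--Schwarz
inequality, $|D\cdot C|\le\ex\,e$. Hence $t_0H-D$ is ample on $S$ for
some positive integer $t_0\le\ex$.

Let $\mathcal F_k$ be the restriction of $\mathcal O_X(D)$ to $X_k$,
and put
\[
 g_k(t)=h^0(\mathcal F_k(tH))-h^1(\mathcal F_k(tH)).
\]
The sections are general, so each $\mathcal F_k$ is reflexive on the
normal variety $X_k$. Thus $g_k(t)=0$ for $t\ll0$. The cohomology
sequence of the restriction to $X_{k-1}$ gives
$g_k(t)-g_k(t-1)\ge g_{k-1}(t)$ for $k\ge3$. Summing repeatedly, we get
\begin{equation}\label{eq:sum}
 g_n(t)\ge\sum_{j\le t}\binom{t-j+n-3}{n-3}g_2(j).
\end{equation}

For $j\le-t_0$, the line bundle $\mathcal F_2(jH)$ has no $H^0$ and no
$H^1$, by Kawamata--Viehweg vanishing and Serre duality. Write
$\chi(j)$ for its Euler characteristic. Since $h^2(\mathcal F_2(jH))$
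does not increase with $j$, we have for $i\ge0$
\[
 g_2(i-t_0)\ge\chi(i-t_0)-\chi(-t_0)=\frac{H\cdot H}{2}\,i\,(i-b),
 \qquad b=2t_0-\frac{(2D-K_S)\cdot H}{H\cdot H}.
\]
With $T=t+t_0$, \eqref{eq:sum} becomes
\[
 g_n(t)\ge\frac{H\cdot H}{2}\binom{T+n-2}{n-1}
 \Bigl(\frac{2(T-1)}{n}+1-b\Bigr).
\]
This is positive for $T>n|b|+1$, and $|b|\le\ex$.
\end{proof}

\section{The number of minimal models}\label{sec:upper}

We now bound the walls of the chambers. Using lengths of extremal rays
for this purpose goes back to Shokurov \cite{Sho}.

\begin{fact}[{Kawamata \cite{Kaw}; see \cite[Theorem 3.25]{KM98}}]
\label{fact:length}
Let $(Y,\Gamma)$ be a klt pair of dimension $n$, projective over $X$.
Every $(K_Y+\Gamma)$-negative extremal ray of $\overline{NE}(Y/X)$ is
spanned by a curve $C$ with $-(K_Y+\Gamma)\cdot C\le2n$.
\end{fact}

\begin{theorem}\label{th:upper}
For every $n\ge3$ there is a constant $C$ such that, for $v\ge2$, an
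$n$-dimensional variety of general type and volume at most $v$ has at
most $\exp(v^C)$ marked minimal models. Each of them has Picard number
at most $v^C$.
\end{theorem}

\begin{proof}
Take $D_1,\dots,D_s$ from Proposition \ref{prop:gens}. By Corollary
\ref{cor:index}, the $rD_i$ are Cartier near $S$. Proposition
\ref{prop:eff} yields effective divisors $D_i^\pm\sim tH\pm rD_i$ with
a common $t\le\ex$. For each crepant divisor $E$, choose $H_E\in|H|$
containing the center of $E$, and put
\[
 \Gamma=\sum_i(D_i^++D_i^-)+\sum_EH_E .
\]
By Theorem \ref{th:crepant}, $\Gamma\sim TK_X$ with $T\le\ex$.

Let $\pi\colon Y\to X$ be a minimal model. Let $G_1,\dots,G_N$ be the
crepant divisors together with the strict transforms of the $D_i^+$.
This list does not depend on $Y$, and $N=\pol$. By Lemma
\ref{lem:hodge}, the $G_j$ span $N^1(Y/X)_\R$. So the Picard number of
$Y$ is at most $N+b_2(X)$, which is $\pol$ by Theorem \ref{th:tri}. If
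$N=0$, then $Y=X$, so we assume $N>0$.

Let $\varepsilon=1/(2M_1T)$. By Proposition \ref{prop:alpha}, the pair
$(Y,\varepsilon\pi^*\Gamma)$ is klt. Since $0\le G_j\le\pi^*\Gamma$, so
are
\begin{equation}\label{eq:pairs}
 (Y,\varepsilon G_j)\qquad\text{and}\qquad
 (Y,\varepsilon(\pi^*\Gamma-G_j)).
\end{equation}
Let $\xi$ span an extremal ray of $\overline{NE}(Y/X)$, and choose $j$
so that $|G_j\cdot\xi|$ is maximal. This maximum is positive. As $K_Y$
and $\pi^*\Gamma$ are trivial on $\xi$, the ray is negative for one of
the pairs \eqref{eq:pairs}. By Fact \ref{fact:length}, it is spanned by
a curve $C$ with $\varepsilon|G_j\cdot C|\le2n$. The same bound then
holds for all $G_i$. The divisors $rG_i$ are Cartier by Corollary
\ref{cor:index}. So $(rG_i\cdot C)_i$ is a nonzero vector of $\Z^N$
with entries of absolute value at most
\[
 U=2nr/\varepsilon\le\ex .
\]

Consider the hyperplanes in $\R^N$ orthogonal to the nonzero integer
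vectors with entries bounded by $U$. There are fewer than $(2U+1)^N$ of
them, so they cut $\R^N$ into at most $(2U+1)^{N^2}$ regions. By
Kleiman's criterion, the nonempty cone
\[
 \mathcal A(Y)=\{a\in\R^N:\ \textstyle\sum a_iG_i\text{ is ample over }X\}
\]
is an intersection of open half-spaces bounded by such hyperplanes.
Hence it contains a region. A rational point of $\mathcal A(Y)$
determines $Y$, as the relative Proj over $X$ of the section algebra of
$\sum a_iG_i$, and this algebra is the same on all minimal models. So
the cones of distinct marked minimal models are disjoint, and their
number is at most $(2U+1)^{N^2}=\ex$.
\end{proof}

Cascini and Tasin \cite[Theorem 1.2]{CT} proved that the volume of a
smooth projective threefold is at most an absolute constant times the
sum of its Betti numbers. This gives the following consequence.

\begin{corollary}\label{cor:betti}
There is an absolute constant $C$ such that a smooth projective
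threefold of general type, whose Betti numbers have sum $b$, has at
most $\exp(b^C)$ marked minimal models.
\end{corollary}

\section{Varieties with many minimal models}\label{sec:lower}

Our examples are fiber products of fibered surfaces, like the
threefolds of Schoen \cite{Sch}.

\begin{theorem}\label{th:lower}
For every $n\ge3$ there is a constant $c>0$ such that, for all large
$v$, some $n$-dimensional variety of general type and volume at most
$v$ has at least $\exp(cv^{n-1})$ pairwise nonisomorphic minimal
models.
\end{theorem}

\begin{proof}
Let $q,q'$ be general ternary quadratic forms, $f$ a general ternary
quartic form, and $\beta_1,\dots,\beta_{n-1}$ general constants. For an
even integer $k\ge2$, define $X\subset\Pp^1\times(\Pp^2)^{n-1}$ by
\[
 t_0^k\,q(p_i)q'(p_i)+t_1^k\beta_if(p_i)=0,\qquad 1\le i\le n-1,
\]
where $p_i$ is the point in the $i$th plane. Put $t=t_1/t_0$. Then $X$
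is the fiber product of $n-1$ families of plane quartics. Their total
spaces are smooth over $t\ne0$, and no two of them have a singular
fiber at the same $t\ne0$. Hence $X$ is smooth away from $t=0$.

At a point with $t=0$, let $I$ be the set of those $i$ for which
$q(p_i)=q'(p_i)=0$. Near this point, $X$ is analytically the product of
a smooth germ and
\[
 \{u_iw_i=t^k\ \text{ for } i\in I\}.
\]
This is the Gorenstein toric variety of the cone over
$[0,k]^I\times\{1\}$. The components of the fiber $t=0$ are products of
smooth conics. So $X$, with this fiber as boundary, is a toroidal
embedding without self-intersection. Its cones are identified,
compatibly with inclusions, with cones over faces of the cube
$[0,k]^{n-1}$. In particular, $X$ has canonical singularities. It is
connected, and hence irreducible.

By adjunction, $K_X=\mathcal O(k(n-1)-2,1,\dots,1)$ is ample. The class
of a point of $\Pp^1$ has square zero, so $K_X^n=O(k)$.

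Consider a regular triangulation of the cube whose vertices are all its
lattice points. It defines a projective toroidal modification $Y\to X$
\cite[Chapter II]{KKMS}. This is crepant, because all rays are generated
at height one. The cones are simplicial, so $Y$ is $\Q$-factorial. The
simplices contain no lattice points besides their vertices, so $Y$ is
terminal. Thus $Y$ is a marked minimal model. The triangulation is
recovered from the way in which the components of the fiber $t=0$ of
$Y$ intersect.

It remains to construct many triangulations. Let $J$ be any set of
lattice points of the cube all of whose coordinates are odd. The height
function $|a|^2$ induces the subdivision into unit cubes, and each unit
cube has exactly one vertex with only odd coordinates. Lower the height
by a small $\epsilon>0$ at the points of $J$, raise it by $\epsilon$ at
the other points with only odd coordinates, and then add a much smaller
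general perturbation. The result is a regular triangulation refining
the unit cubes. If the odd vertex $a$ of a unit cube lies in $J$, then
every maximal simplex in that cube contains $a$. Otherwise, the convex
hull of the remaining vertices is a union of simplices. It has full
dimension because $n-1\ge2$, so some maximal simplex omits $a$. Hence
the triangulation determines $J$, and $X$ has at least
$2^{(k/2)^{n-1}}$ marked minimal models.

Two markings of the same variety differ by a birational automorphism of
$X$. The number of these automorphisms is $O(K_X^n)$ by
\cite[Theorem 1.1]{HMX}. The theorem follows on taking $k$ to be the
largest even integer with $K_X^n\le v$.
\end{proof}

\noindent{\bf Open question.} Does $\log\mu_n(v)$ have the order
$v^{n-1}$ of the lower bound? A first step would be to decide whether
the number of crepant divisors in Theorem \ref{th:crepant} is
$O(v^{n-1})$.

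\begin{thebibliography}{99}\small

\bibitem{AdJ} D.~Abramovich and A.~J. de Jong, Smoothness,
semistability, and toroidal geometry, \emph{J. Algebraic Geom.} 6
(1997).

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F. Roy, \emph{Algorithms in
Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{Bie} P.~Bie, Sharp volume bounds in Picard rank one and
polynomial bounds for log Calabi--Yau surfaces, arXiv:2609.23763.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
Existence of minimal models for varieties of log general type,
\emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{BP} F.~Bogomolov and T.~Pantev, Weak Hironaka theorem,
\emph{Math. Res. Lett.} 3 (1996).

\bibitem{CL} P.~Cascini and V.~Lazi\'c, On the number of minimal models
of a log smooth threefold, \emph{J. Math. Pures Appl.} 102 (2014).

\bibitem{CT} P.~Cascini and L.~Tasin, On the Chern numbers of a smooth
threefold, \emph{Trans. Amer. Math. Soc.} 370 (2018).

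\bibitem{Coh} P.~J. Cohen, Decision procedures for real and $p$-adic
fields, \emph{Comm. Pure Appl. Math.} 22 (1969).

\bibitem{GM80} M.~Goresky and R.~MacPherson, Intersection homology
theory, \emph{Topology} 19 (1980).

\bibitem{GM88} M.~Goresky and R.~MacPherson, \emph{Stratified Morse
Theory}, Springer, 1988.

\bibitem{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell,
Differential forms on log canonical spaces, \emph{Publ. Math. IH\'ES}
114 (2011).

\bibitem{HM} C.~Hacon and J.~McKernan, Boundedness of pluricanonical
maps of varieties of general type, \emph{Invent. Math.} 166 (2006).

\bibitem{HMX} C.~Hacon, J.~McKernan and C.~Xu, On the birational
automorphisms of varieties of general type, \emph{Ann. of Math.} 177
(2013).

\bibitem{HQZ} J.~Han, L.~Qi and Z.~Zhuang, Boundedness in general type
MMP, arXiv:2506.20183.

\bibitem{Kaw} Y.~Kawamata, On the length of an extremal rational curve,
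\emph{Invent. Math.} 105 (1991).

\bibitem{KaMa} Y.~Kawamata and K.~Matsuki, The number of the minimal
models for a 3-fold of general type is finite, \emph{Math. Ann.} 276
(1987).

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat,
\emph{Toroidal Embeddings I}, Lecture Notes in Math. 339, Springer,
1973.

\bibitem{Kol} J.~Koll\'ar, Effective base point freeness, \emph{Math.
Ann.} 296 (1993).

\bibitem{KM92} J.~Koll\'ar and S.~Mori, Classification of
three-dimensional flips, \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of
Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem{Mar} D.~Martinelli, Effective bounds for the number of
MMP-series of a smooth threefold, arXiv:1612.05449.

\bibitem{MST} D.~Martinelli, S.~Schreieder and L.~Tasin, On the number
and boundedness of log minimal models of general type, \emph{Ann. Sci.
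\'Ec. Norm. Sup\'er.} 53 (2020); arXiv:1610.08932.

\bibitem{MN} M.~Musta\c t\u a and J.~Nicaise, Weight functions on
non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton,
\emph{Algebr. Geom.} 2 (2015).

\bibitem{PP} S.~G. Park and M.~Popa, $\Q$-factoriality and Hodge--Du
Bois theory, arXiv:2508.17748.

\bibitem{PR} A.~Parusi\'nski and G.~Rond, The Abhyankar--Jung theorem,
\emph{J. Algebra} 365 (2012).

\bibitem{Sch} C.~Schoen, On fiber products of rational elliptic
surfaces with section, \emph{Math. Z.} 197 (1988).

\bibitem{Sho} V.~V. Shokurov, 3-fold log models, \emph{J. Math. Sci.}
81 (1996).

\bibitem{Tak} S.~Takayama, Pluricanonical systems on algebraic
varieties of general type, \emph{Invent. Math.} 165 (2006).

\bibitem{Tsu} H.~Tsuji, Pluricanonical systems of projective varieties
of general type II, \emph{Osaka J. Math.} 44 (2007).

\bibitem{XZ} C.~Xu and Z.~Zhuang, Uniqueness of the minimizer of the
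normalized volume function, \emph{Camb. J. Math.} 9 (2021).

\end{thebibliography}

\end{document}
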